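\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tmix}{t_{\textsc{mix}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title{The mixing exponent of the asymmetric zero-range process\\ on the cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the totally asymmetric zero-range process on the cycle of length $n$, at positive density, with a concave jump rate subject to a mild strictness condition. We show that its worst-case total-variation mixing time lies between $cn^{3/2}$ and $Cn^{3/2}\log n$. This confirms a conjecture of Jara for an infinite-dimensional family of models, most of which have no known exact solution. For arbitrary monotone Lipschitz rates and arbitrary bias, the lower bound still holds. If moreover the flux is curved, then $n^{3/2}$ is the exact order of the time needed to reach equilibrium up to $\delta\sqrt n$ misplaced particles, for small $\delta>0$. The proof uses a discrete integration by parts, a maximum principle, an approximate variational formula and planarity.
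\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model and results}

In Spitzer's \emph{zero-range process} \cite{Spitzer}, particles leave a site at a rate determined by the number of particles it holds. For constant rates on the complete graph, Merle and Salez \cite{MS} showed that equilibrium is reached as soon as the largest pile has dissolved. We study the opposite geometry, in which particles drift around the cycle $\dZ_n=\dZ/n\dZ$. The state space and the generator are
\begin{align*}
\Omega&:=\Big\{\eta\in\dZ_+^{\dZ_n}\colon \sum_x\eta_x=m\Big\},\\
(\cL f)(\eta)&:=\sum_{x\in\dZ_n}g(\eta_x)\Big(p\,f(\eta-\delta^x+\delta^{x+1})+(1-p)f(\eta-\delta^x+\delta^{x-1})-f(\eta)\Big),
\end{align*}
where $\delta^x$ denotes one particle at $x$. The bias $p\in(\frac12,1]$ and the rate function $g$ are fixed. Writing $g'_j:=g(j)-g(j-1)$, we always assume that
\begin{equation}\label{monotone}
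g(0)=0<g(1),\qquad g'_j\ge 0,\qquad \sup_{j\ge1} g'_j<\infty,
\end{equation}
and we work in the regime $n\to\infty$, $m/n\to\rho\in(0,\infty)$.

For each $\lambda>0$, there is a unique $\phi(\lambda)>0$ such that the law
\[
\nu_\lambda(j):=\frac1{Z(\lambda)}\,\frac{\phi(\lambda)^j}{g(1)\cdots g(j)},\qquad j\in\dZ_+,
\]
has mean $\lambda$. The stationary law $\pi$ is that of $n$ independent $\nu_\lambda$-variables conditioned to sum to $m$. The \emph{flux} at density $\lambda$ is $(2p-1)\phi(\lambda)$. With $P_t=e^{t\cL}$ and $\varepsilon\in(0,1)$, the \emph{mixing time} is
\[
\tmix(\varepsilon):=\min\Big\{t\ge0\colon\max_{\eta\in\Omega}\|P_t(\eta,\cdot)-\pi\|_{\textsc{tv}}\le\varepsilon\Big\}.
\]

Jara conjectured that a conservative system on the cycle, with local interactions and a flux whose second derivative does not vanish, mixes in time $n^{3/2}$, possibly up to poly-logarithmic factors; see \cite[Section 1.4]{SS}. Schmid and Sly \cite{SS} proved this for the totally asymmetric simple exclusion process (TASEP), which is exactly solvable. Our main result establishes the conjecture for all totally asymmetric zero-range processes whose rates are concave in the following sense:
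\begin{equation}\label{concave}
g'_{j+1}\le(1-\epsilon_j)\,g'_j\quad\text{for all }j\ge1,\qquad\text{where }\epsilon_j\in(0,1)\text{ and }\log\epsilon_j=o(j).
\end{equation}
Examples include $g(j)=j^\alpha$ with $0<\alpha<1$, $\log(1+j)$, $j/(j+1)$, $j+\sqrt j$, $1-q^j$ with $0<q<1$, and the unit rate $\one_{(j\ge1)}$.

\begin{theorem}[Mixing exponent]\label{th:main}
Assume that $p=1$ and that \eqref{concave} holds. For each $\varepsilon\in(0,1)$, there are $c,C>0$, depending only on $g,\rho,\varepsilon$, such that for all large $n$,
\[
c\,n^{3/2}\ \le\ \tmix(\varepsilon)\ \le\ C\,n^{3/2}\log n.
\]
\end{theorem}

In particular, every non-zero eigenvalue of $-\cL$ has real part at least $c\,n^{-3/2}/\log n$, far above the diffusive order $n^{-2}$.

Much of the argument needs neither concavity nor total asymmetry. Let $d(\eta,\xi):=\frac12\sum_x|\eta_x-\xi_x|$ be the number of particles one must move to turn $\eta$ into $\xi$. Let $\tmix(\varepsilon;r)$ be the first time $t$ at which, from every initial state, $\eta(t)$ can be coupled with $\xi\sim\pi$ so that $\PP(d(\eta(t),\xi)>r)\le\varepsilon$. Thus $\tmix(\varepsilon;0)=\tmix(\varepsilon)$.

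\begin{theorem}[General monotone rates]\label{th:general}
Assume only \eqref{monotone}, and let $p\in(\frac12,1]$ and $\varepsilon\in(0,1)$.
\begin{enumerate}[(i)]
\item There is $c>0$ such that $\tmix(\varepsilon)\ge\tmix(\varepsilon;c\sqrt n)\ge c\,n^{3/2}$ for all large $n$.
\item If $\phi''(\rho)\ne0$, then $\tmix(\varepsilon;\delta\sqrt n)=\cO(n^{3/2})$ for every fixed $\delta>0$.
\end{enumerate}
\end{theorem}

We expect that the logarithm in Theorem \ref{th:main} can be removed and that there is no cutoff, but we prove neither. We also do not obtain the total-variation upper bound when $p<1$ or when \eqref{concave} fails.

\subsection{The shock-wave heuristic}

An excess of $a$ particles spread over half of the cycle changes the local density by about $a/n$. When the flux is curved, it changes the speed of density waves by the same order. The wave therefore breaks, and loses half of its amplitude in time $n^2/a$. This mechanism disposes of a condensate in time $\cO(n)$, and then slows down. It reaches the size $a\asymp\sqrt n$ of the equilibrium fluctuations at time $n^{3/2}$.

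Total variation requires much more. Two coupled copies of the system still differ by about $\sqrt n$ particles at that time, and the same mechanism would need time $n^2$ to remove the last one. Here concavity helps. It makes the integrated density at time $t$ approximately a minimum, over the starting point, of the initial data plus a random cost. A discrepancy can then survive only if two nearly optimal starting points lie on either side of it.

Suppose these points are at distance $\ell$. Equilibrium fluctuations separate their values by about $\sqrt\ell$. On the other hand, the dependence of the cost on the starting point varies with the endpoint by only $\sqrt n$ in total, hence by about $\ell/\sqrt n$ over a typical arc of length $\ell$. The arc around a discrepancy is typical, because its position is determined by the past and the cost by the future. Since $\ell/\sqrt n\ll\sqrt\ell$ for $\ell\ll n$, the discrepancy is unlikely to survive.

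\subsection{Proof outline}

Throughout, $n$ is large and $c,C$ are positive constants that do not depend on $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $\cO(n^{-q})$ for every $q$, uniformly in the deterministic data. We write $\Omega_k,\pi_k,\EE_k$ for the state space, stationary law and stationary expectation with $k$ particles. An \emph{arc} is a cyclic interval, possibly empty or full. We set $\eta(I):=\sum_{x\in I}\eta_x$ and $\osc:=\max-\min$.

\paragraph{The coupling.}
To each site $x$ and each \emph{level} $j\ge1$, attach two Poisson clocks of rates $pg'_j$ and $(1-p)g'_j$. When the first (resp.\ second) rings, a particle jumps from $x$ to the right (resp.\ left), provided that $\eta_x\ge j$. All our processes use the same clocks. The order $\eta\le\xi$ is then preserved. The units of $\xi-\eta$, called \emph{discrepancies}, move by nearest-neighbour steps and annihilate when opposite signs meet. Hence neither $d(\eta,\xi)$ nor the number of sign changes of $\xi-\eta$ around the cycle can increase. Taking a stationary law of the coupled chain on ordered tuples, we obtain a jointly stationary family
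\[
\zeta^0(t)\le\zeta^1(t)\le\dots\le\zeta^{2m}(t),\qquad \zeta^k(t)\sim\pi_k.
\]

\paragraph{Heights.}
A \emph{height function} of $\eta\in\Omega_k$ is a map $h\colon\dZ\to\dZ$ with $h(x-1)-h(x)=\eta_x$. Its evolution $h_t$ increases by one on $x+n\dZ$ at each jump from $x$ to $x+1$, and decreases by one there at each reverse jump. For any two height functions, the difference $u=h'-h$ obeys a \emph{maximum principle}:
\begin{equation}\label{maxprinciple}
\text{when $u_t(z)$ changes, it moves by one unit towards $u_t(z-1)$ or $u_t(z+1)$.}
\end{equation}
For instance, a jump from $z$ to $z+1$ affects $\eta'$ alone only if $\eta'_z>\eta_z$, that is, if $u(z-1)>u(z)$. In particular, the order $h\le h'$ is preserved. When the particle numbers agree, $u$ is periodic, $\max u_t$ does not increase and $\min u_t$ does not decrease. We then call $u$ \emph{unimodal} if $\eta'-\eta$ changes sign at most twice around the cycle. This property is preserved, and it implies $d(\eta,\eta')=\osc u$.

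\paragraph{Sources.}
Given $\eta^-\in\Omega_{k-1}$, choose height functions $h^{[x]}$ of $\eta^-+\delta^x$, $x\in\dZ$, with $h^{[x+1]}=h^{[x]}+\one_{x+n\dZ}$. They increase with $x$, and $h^{[x+n]}=h^{[x]}+1$. Both properties persist in time. So for each $(t,y)$ there is a unique $\gamma_t(y)\in\dZ_n$, which we call the \emph{source} of $(t,y)$ over $\eta^-$, such that
\begin{equation}\label{source}
h_t^{[x+1]}(y)-h_t^{[x]}(y)=\one_{(\gamma_t(y)=x\bmod n)}.
\end{equation}

The proof has four steps. In Section \ref{sec:eq}, we use \eqref{source} to bound certain covariances at equilibrium. This yields Theorem \ref{th:general}(i), and the following estimate on the \emph{current} $J_t:=\frac1n\sum_{y=1}^n(h_t(y)-h(y))$.

\begin{proposition}[Current fluctuations]\label{pr:current}
Under $\pi_k$, we have $\Var(J_t)\le Ct/\sqrt n$ for all $t\ge0$, uniformly for $k/n$ in a compact subset of $(0,\infty)$.
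\end{proposition}

In Section \ref{sec:profile}, we compare the currents at three nearby densities to show that all configurations become trapped between two stationary ones.

\begin{proposition}[Sandwich]\label{pr:sandwich}
Assume that $\phi''(\rho)\neq0$. For any $\delta,\varepsilon>0$, there is $C$ such that, with $r=\lfloor\delta\sqrt n\rfloor$,
\[
\PP\Big(\zeta^{m-r}(t)\le\xi(t)\le\zeta^{m+r}(t)\ \text{ for all }\xi\in\Omega\text{ and all }t\ge Cn^{3/2}\Big)\ \ge\ 1-\varepsilon.
\]
\end{proposition}

On this event $d(\xi(t),\zeta^m(t))\le r$, so Theorem \ref{th:general}(ii) follows.

The last two steps assume $p=1$ and \eqref{concave}. We fix an integer $K\ge2\rho$, set $R:=n^{1/100}$, and choose $L=L(n)$ such that
\begin{equation}\label{def:L}
\log n\ll L\le\log^2n,\qquad \min_{j\le4L}\epsilon_j=n^{-o(1)}.
\end{equation}
This is possible because $\log\epsilon_j=o(j)$. A configuration $\omega$ is \emph{$a$-regular} if $\omega(I)\le a|I|+L$ for every arc $I$. If $\omega$ has at least $m$ particles, its \emph{wedge} at $x$ consists of the first $m$ particles found at the sites $x,x-1,x-2,\ldots$ We identify it with its height function $W^x$, normalized so that
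\[
W^x(z)=\min\big\{m,\ \omega((z,x])\big\},\qquad x-n\le z\le x.
\]
Section \ref{sec:variational} shows that the wedges nearly determine the evolution of every configuration below $\omega$.

\begin{proposition}[Variational formula]\label{pr:var}
Let $\omega$ be $2K$-regular, and let $\eta^-\le\eta\le\omega$ with $\eta^-\in\Omega_{m-1}$ and $\eta\in\Omega$. Let $h$ be a height function of $\eta$. Then $h_t(y)\le h(x)+W_t^x(y)$ for all $t,x,y$. Moreover, w.o.p., for all $t\le n^2$ and all $y$,
\[
h(x)+W^x_t(y)\le h_t(y)+R\qquad\text{when }x=\gamma_t(y).
\]
\end{proposition}

Note that $h(x)+W^x_t(y)$ depends only on $x\bmod n$. In Section \ref{sec:coalescence}, we turn the second half of the heuristic into the following estimate, and iterate it to prove Theorem \ref{th:main}.

\begin{proposition}[Contraction]\label{pr:contraction}
There are a time $T=\cO(n^{3/2})$ and a set $\Omega_\star\subseteq\Omega$ with $\pi(\Omega_\star)\ge0.99$ for which the following holds. Let $\eta\in\Omega_\star$ and $\xi\in\Omega$ be such that $\eta\vee\xi$ is $K$-regular. If their height difference is unimodal, or has oscillation at most $n^{1/20}$, then
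\[
\EE\big[d(\eta(T),\xi(T))\big]\le\tfrac34\,d(\eta,\xi).
\]
\end{proposition}

\subsection{Related works}

The mean-field analysis of Merle and Salez \cite{MS} was extended to monotone rates by Hermon and Salez \cite{HS} and by Tran \cite{Tran}. On the cycle, the unit-rate process is the exclusion process seen through its gaps. In the symmetric case, the latter has cutoff at a time of order $n^2\log n$ by work of Lacoin \cite{Lacoin}; see Hermon, Kozma and Salez \cite{HKS} for other geometries.

With a drift, comparison with the symmetrized chain as in Fill \cite{Fill} cannot go below the diffusive scale. The exponent $3/2$ is that of the Kardar--Parisi--Zhang (KPZ) class, and appears in the Bethe ansatz computations of Gwa and Spohn \cite{GS}. For exclusion processes, limit theorems on this timescale were obtained by Baik and Liu \cite{BL} and by Aggarwal, Corwin and Schmid \cite{ACS}. The order in Proposition \ref{pr:current} matches the exact result of Derrida, Evans and Mukamel \cite{DEM} for TASEP. The closest work to ours is that of Schmid and Sly \cite{SS}. They determine the mixing time of TASEP up to constants, for any number of particles, and rule out cutoff. Their result is sharper than ours for that model, and rests on estimates for exponential last-passage percolation. We are not aware of an earlier proof of Jara's conjecture for a system that is not exactly solvable.

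Several of our tools have precursors. The geometric bound in Lemma \ref{lm:layer} is the \emph{microscopic concavity} of Bal\'azs and Sepp\"al\"ainen \cite{BS10} and Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS}. The latter used it to obtain the KPZ exponents on $\dZ$ when the $\epsilon_j$ are bounded below. We adapt it to discrepancies of both signs. The function $\tau$ in Lemma \ref{lm:cov} appears in \cite{BS07}. Exact variational formulas for particle systems are due to Sepp\"al\"ainen \cite{Sep}, and an approximate one for asymmetric exclusion is used by Aggarwal, Corwin and Hegde \cite{ACH}. Ordering coupled configurations and counting their sign changes goes back to Liggett \cite{Liggett}. Comparison with two stationary profiles is standard in last-passage percolation \cite{CP}, and the decay rate in our heuristic is that of periodic entropy solutions \cite{Lax}. Finally, we use path coupling \cite{BD}, as was done for the mean-field process in \cite{HS}.

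\section{Fluctuations at equilibrium}\label{sec:eq}

In this section, only \eqref{monotone} is assumed. All estimates are uniform over densities in a compact subset of $(0,\infty)$.

\subsection{Static estimates}

The law $\nu_\lambda$ has exponential tails. Writing $\chi$ for its variance, we have $\nu_\lambda(g)=\phi$ and $\phi'=\phi/\chi$, and these functions of $\lambda$ are smooth. Let $S_\ell$ be a sum of $\ell$ independent $\nu_\lambda$-variables. The local limit theorem (see \cite[Appendix 2]{KL}) gives
\begin{equation}\label{llt}
\max_j\PP(S_\ell=j)\le\frac C{\sqrt\ell},\qquad\text{and}\qquad \PP(S_\ell=j)\ge\frac c{\sqrt\ell}\quad\text{when }\lambda=j/\ell.
\end{equation}
Take $\lambda=k/n$. By \eqref{llt}, the $\pi_k$-law of any $\lceil n/2\rceil$ sites has density at most $C$ with respect to the product law. Moment and Chernoff bounds for independent variables therefore transfer to $\pi_k$. In particular, by Doob's inequality, every $f$ of polynomial growth satisfies
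\begin{equation}\label{doob}
\EE_k\Big[\max_{I\text{ arc}}\Big|\sum_{x\in I}\big(f(\eta_x)-\nu_\lambda(f)\big)\Big|^2\Big]\le Cn.
\end{equation}
Thus the \emph{amplitude} $A(\eta):=\max_I|\eta(I)-k|I|/n|$ of $\eta\in\Omega_k$ satisfies $\EE_k[A^2]\le Cn$.

Set $\bar g_k:=\EE_k[g(\eta_0)]$. The product form of $\pi_k$ gives, for every function $F$ and site $x$,
\begin{equation}\label{palm}
\EE_k[g(\eta_x)F(\eta)]=\bar g_k\,\EE_{k-1}[F(\eta+\delta^x)],\qquad \bar g_k=\phi(\lambda)\,\frac{\PP(S_n=k-1)}{\PP(S_n=k)}.
\end{equation}
Let $\psi$ be the centered characteristic function of $\nu_\lambda$, and $\chi_3$ its third cumulant. Then
\[
\PP(S_n=k-1)-\PP(S_n=k)=\frac1{2\pi}\int_{-\pi}^{\pi}(e^{is}-1)\psi(s)^n\,ds.
\]
The range $|s|>n^{-2/5}$ is negligible. On the rest, $\psi(s)^n=e^{-n\chi s^2/2}\big(1-\frac i6n\chi_3s^3+\cO(ns^4+n^2s^6)\big)$. Integrating, we obtain
\begin{equation}\label{expansion}
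\bar g_k=\phi(\lambda)\Big(1+\frac{\chi_3-\chi}{2\chi^2\,n}\Big)+\cO(n^{-3/2}).
\end{equation}

\subsection{A covariance bound}

Let $\widehat g(j):=g(j)-\phi(\lambda)-\phi'(\lambda)(j-\lambda)$ be the non-linear part of $g$ at density $\lambda=k/n$. In the next lemma, the Cauchy--Schwarz inequality would only give $Cn$.

\begin{lemma}[Covariance bound]\label{lm:cov}
Let $F\colon\Omega_k\to\mathbb C$ satisfy $\Var_k(F)\le Cn$ and
\begin{equation}\label{bv}
\sum_{x\in\dZ_n}\big|F(\eta+\delta^{x+1})-F(\eta+\delta^x)\big|\le C\qquad\text{for all }\eta\in\Omega_{k-1}.
\end{equation}
Let $e_x\equiv1$ or $e_x=e^{2\pi ix/n}$. Then $\big|\Cov_k\big(\sum_xe_x\widehat g(\eta_x),F\big)\big|\le C'\sqrt n$.
\end{lemma}

\begin{proof}
We may assume that $\EE_k[F]=0$. Set
\[
\tau(j):=\frac1{\nu_\lambda(j)}\sum_{i>j}(i-\lambda)\nu_\lambda(i),\qquad f:=1-\frac\tau\chi,\qquad S(\eta):=\sum_xe_xf(\eta_x).
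\]
Then $\nu_\lambda(f)=0$. Also $|f(j)|\le C(1+j)$, because $\nu_\lambda(i+1)/\nu_\lambda(i)$ is non-increasing and eventually less than $1$. From $g(j)\tau(j-1)-\phi\,\tau(j)=\phi\,(j-\lambda)$, we get $\widehat g(j)=g(j)f(j-1)-\phi f(j)$. Couple $\eta\sim\pi_{k-1}$ and $\eta'\sim\pi_k$ so that $\eta'=\eta+\delta^X$. By \eqref{palm},
\begin{align*}
\EE_k\Big[F\sum_xe_x\widehat g(\eta_x)\Big]={}&\bar g_k\,\EE\Big[\sum_xf(\eta_x)\,e_x\big(F(\eta+\delta^x)-F(\eta')\big)\Big]\\
&+(\bar g_k-\phi)\,\EE\big[S(\eta)F(\eta')\big]+\phi\,\EE\big[(S(\eta)-S(\eta'))F(\eta')\big].
\end{align*}
By \eqref{bv}, the sequence $e_x(F(\eta+\delta^x)-F(\eta'))$ is bounded and has bounded total variation. Summation by parts and \eqref{doob} show that the first term is $\cO(\sqrt n)$; here we also use $\nu_{\lambda-1/n}(f)=\cO(1/n)$. The second term is $\cO(1)$, by \eqref{doob} and \eqref{expansion}. The third is at most $C\sqrt n\,\EE[(1+\eta_X)^2]^{1/2}$ in modulus. Now, by \eqref{palm},
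\[
3\,\EE[\eta_X^2]\le\EE\Big[\sum_x\big((\eta'_x)^3-\eta_x^3\big)\Big]=-\frac n{\bar g_k}\Cov_k\big(g(\eta_1),\eta_0^3\big).
\]
By exchangeability and \eqref{doob},
\[
n(n-1)\Cov_k\big(g(\eta_1),\eta_0^3\big)=\Cov_k\Big(\sum_xg(\eta_x),\sum_x\eta_x^3\Big)-n\Cov_k\big(g(\eta_0),\eta_0^3\big)=\cO(n).
\]
Thus $\EE[\eta_X^2]=\cO(1)$, which completes the proof.
\end{proof}

\subsection{The current and the slowest mode}

\begin{proof}[Proof of Proposition \ref{pr:current}]
Let $F_s(\eta)$ be the mean of $J_s$ starting from $\eta$. By the maximum principle, $|F_s(\eta)-F_s(\xi)|\le A(\eta)+A(\xi)$, so $\Var_k(F_s)\le Cn$. By \eqref{source}, for $\eta^-\in\Omega_{k-1}$,
\begin{equation}\label{def:w}
F_s(\eta^-+\delta^{x+1})-F_s(\eta^-+\delta^x)+\frac1n\ =\ \frac1n\sum_{y=1}^n\PP(\gamma_s(y)=x)\ =:\ w_s(\eta^-,x).
\end{equation}
Since $w_s(\eta^-,\cdot)$ is a probability vector, $F_s$ satisfies \eqref{bv}. Now $J_t$ is the sum of a martingale of variance $\bar g_kt/n$ and of $\int_0^tb(\eta(s))\,ds$, where $b(\eta):=\frac{2p-1}n\sum_xg(\eta_x)$. Hence $F_s=\int_0^sP_ub\,du$, and by stationarity the integral has variance $2\int_0^t\Cov_k(b,F_s)\,ds$. On $\Omega_k$, the sums $\sum_xg(\eta_x)$ and $\sum_x\widehat g(\eta_x)$ differ by a constant. Lemma \ref{lm:cov} thus gives $|\Cov_k(b,F_s)|\le C/\sqrt n$.
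\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}(i)]
Let $e_x=e^{2\pi ix/n}$ and $\Psi(\eta):=\sum_xe_x\eta_x$. We have $\Var_m(P_t\Psi)\le\Var_m(\Psi)\le Cn$. By \eqref{source} and summation by parts,
\[
\big|P_t\Psi(\eta^-+\delta^{x+1})-P_t\Psi(\eta^-+\delta^x)\big|\le2\pi\,w_t(\eta^-,x),
\]
so $P_t\Psi$ satisfies \eqref{bv}. The adjoint $\cL^*$ is obtained by exchanging $p$ and $1-p$. Therefore,
\[
\cL^*\Psi=\mu\Big(\phi'(m/n)\,\Psi+\sum_xe_x\widehat g(\eta_x)\Big),\qquad\mu:=pe_{-1}+(1-p)e_1-1,
\]
where $|\mu|\le C/n$ and $-C/n^2\le\operatorname{Re}\mu\le0$. By Lemma \ref{lm:cov}, the function $\Gamma(t):=\EE_m[\Psi\,\overline{P_t\Psi}]$ satisfies $\Gamma'=\mu\phi'(m/n)\Gamma+\cO(n^{-1/2})$. Hence $|\Gamma(t)|\ge\Gamma(0)-Ct/\sqrt n$. In other words, there is a complex number $z_t$ of modulus one such that
\begin{equation}\label{slowmode}
\EE_m\big[|\Psi(\eta(t))-z_t\Psi(\eta(0))|^2\big]\le Ct/\sqrt n.
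\end{equation}

Under $\pi$, the variable $\operatorname{Re}\Psi/\sqrt n$ converges in law to a Gaussian of variance $\chi(\rho)/2$. This follows from the combinatorial central limit theorem \cite{Hajek}, applied conditionally on the multiset of occupation numbers, whose empirical moments converge by \eqref{doob}. We may thus choose $s>0$ so that $\pi(|\Psi-z|\le2s\sqrt n)\le\frac{1-\varepsilon}3$ for all $z\in\mathbb C$. If $c$ is small and $t\le cn^{3/2}$, then \eqref{slowmode} provides an initial state $\eta$ for which $|\Psi(\eta(t))-z_t\Psi(\eta)|>s\sqrt n$ has probability at most $\frac{1-\varepsilon}3$. Under any coupling with $\xi\sim\pi$, we then have
\[
2\,d(\eta(t),\xi)\ge|\Psi(\eta(t))-\Psi(\xi)|>s\sqrt n
\]
with probability greater than $\varepsilon$. Taking also $c\le s/2$ proves the claim.
\end{proof}

\section{Relaxation of the density profile}\label{sec:profile}

Here we prove Proposition \ref{pr:sandwich}. The idea is that a single surviving discrepancy of the wrong sign forces the current to be almost affine in the density, which curvature forbids.

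\subsection{One discrepancy blocks the current}

Fix an integer $r$ with $0<|r|\le m/2$. For $i\in\{0,1,2\}$, let $h^i$ and $J^i$ be a height function and the current of $\eta^i:=\zeta^{m+ir}$. Set $B_t:=A(\eta^0(t))+2A(\eta^1(t))+A(\eta^2(t))$. The following statement is deterministic.

\begin{lemma}[Blocking]\label{lm:block}
Let $\xi\in\Omega$. Suppose that $r>0$ and $\xi(t)\not\le\eta^2(t)$, or that $r<0$ and $\xi(t)\not\ge\eta^2(t)$. Then
\[
|J_t^0-2J_t^1+J_t^2|\le4A(\xi)+2B_0+B_t.
\]
\end{lemma}

\begin{proof}
Suppose first that $r>0$. Trace back a positive discrepancy of $\xi(t)-\eta^2(t)$. This gives a nearest-neighbour path $(Z_s)_{s\le t}$, which we lift to $\dZ$, along which $\xi>\eta^2\ge\eta^i$. The path moves only with a particle of $\xi$, at a ring that affects none of the $\eta^i$.

Fix $i$, and let $u=h-h^i$, where $h$ is a height function of $\xi$. Then $u_s(z+n)=u_s(z)+i|r|$ and $u_s(Z_s-1)>u_s(Z_s)$. Consider the finite quantities
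\[
M_s^+:=\max_{z<Z_s}u_s(z),\qquad M_s^-:=\min_{z\ge Z_s}u_s(z).
\]
We claim that $M^+$ never increases and $M^-$ never decreases. While $Z$ stays put, this follows from \eqref{maxprinciple} and $u(Z-1)>u(Z)$. When $Z$ moves right, $u(Z)$ increases by one, to a value at most $u(Z-1)$, and joins the left half-line. When $Z$ moves left, $u(Z-1)$ decreases by one, to a value at least $u(Z)$, and joins the right half-line. The claim follows.

Consequently, both $u_0(Z_0)$ and $u_t(Z_t)$ lie in $[M_0^-,M_0^+]$. The length of this interval is a sum of $\xi-\eta^i$ over consecutive sites. Since $\eta^i$ has at least as many particles as $\xi$, it is at most $A(\xi)+A(\eta^i(0))$. Taking the second difference in $i$ eliminates $h$. So the periodic function $H:=h^0-2h^1+h^2$ satisfies
\[
|H_t(Z_t)-H_0(Z_0)|\le4A(\xi)+B_0.
\]
Finally, $H_s$ differs from its spatial average by at most $B_s$, and the increment of this average is $J^0_t-2J^1_t+J^2_t$. When $r<0$, the same proof applies to a positive discrepancy of $\eta^2-\xi$ and to $u=h^i-h$.
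\end{proof}

\subsection{Halving the amplitude}

\begin{proof}[Proof of Proposition \ref{pr:sandwich}]
We may assume that $\delta\le1$. Fix $c_1\in(0,\frac18)$ such that $\phi''$ does not vanish on $[(1-3c_1)\rho,(1+3c_1)\rho]$. Let $\frac\delta3\sqrt n\le r\le c_1m$. By \eqref{expansion}, for $n$ large,
\[
|\bar g_m-2\bar g_{m\pm r}+\bar g_{m\pm2r}|\ge c\,r^2/n^2,
\]
where $c$ does not depend on $\delta$. Recall that $\EE_k[J_t]=(2p-1)\bar g_kt$. Given $a>0$, set $t:=C_1an^2/r^2$. We choose $C_1$ so that the second difference in Lemma \ref{lm:block}, for $r$ and for $-r$, has a mean of modulus at least $9a$.

By Proposition \ref{pr:current}, \eqref{doob} and Chebyshev's inequality, outside an event of probability
\begin{equation}\label{failure}
C\,\frac{n+t/\sqrt n}{a^2},
\end{equation}
both second differences are at least $8a$ in modulus, and the five stationary configurations involved have amplitude at most $a/4$ at times $0$ and $t$. If $A(\xi)\le a$, the bound in Lemma \ref{lm:block} is then at most $7a$. Hence, simultaneously for all such $\xi$,
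\begin{equation}\label{step}
\zeta^{m-2r}(t)\le\xi(t)\le\zeta^{m+2r}(t),\qquad\text{and so}\qquad A(\xi(t))\le\frac a4+2r.
\end{equation}

Let $M$ be a large constant. Every $\xi\in\Omega$ has $A(\xi)\le m$. Apply \eqref{step} on successive time intervals, with $a=m,m/2,m/4,\ldots$ and $r=\lfloor c_1a\rfloor$, for as long as $a\ge M\sqrt n$. Each step halves the bound on the amplitude, lasts $\cO(n^2/a)$, and fails with probability $\cO(n/a^2)$. So after a time $\cO(n^{3/2})$, all amplitudes are at most $M\sqrt n$, except with probability $C/M^2$.

Apply \eqref{step} once more, with $a=M\sqrt n$ and $r=\lfloor\delta\sqrt n/2\rfloor$. This takes time at most $CM\delta^{-2}n^{3/2}$. By \eqref{failure}, it fails with probability at most $C(1+M\delta^{-2})/M^2$. The total failure probability is below $\varepsilon$ for $M$ large, and the sandwich persists at all later times.
\end{proof}

\section{The approximate variational formula}\label{sec:variational}

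From now on, $p=1$ and \eqref{concave} holds. We first check that $\phi''<0$, a known fact (see \cite{BKS}) which makes Proposition \ref{pr:sandwich} available. The function $\widehat g$ is concave, non-zero, and orthogonal to affine functions in $L^2(\nu_\lambda)$. The set where it is positive is thus a non-empty interval $(\alpha,\beta)$, whose finite endpoints we take to be half-integers. We have $\beta<\infty$, since otherwise $\widehat g(j)(j-\alpha)$ would have positive mean. Differentiating $\nu_{\lambda'}(\widehat g)$ twice in $\log\phi(\lambda')$ at $\lambda'=\lambda$ gives
\[
\chi^2\phi''(\lambda)=\sum_j\nu_\lambda(j)\,\widehat g(j)\,j^2=\sum_j\nu_\lambda(j)\,\widehat g(j)(j-\alpha)(j-\beta)<0.
\]

\subsection{The first layer of a perturbation}

The next lemma says that if raising the initial height by one unit on an arc has no effect at $(t,y)$, then raising it much more has little effect.

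\begin{lemma}[First layer]\label{lm:layer}
Suppose that $g'_{j+1}\le\theta g'_j$ for all $j\ge1$, where $\theta\in(0,1)$, $1-\theta=n^{-o(1)}$, and $g(1)$ is fixed. Let $h,h'$ be height functions of $\eta,\eta'\in\Omega$ such that $v=h'-h$ is unimodal with minimum $0$. Let $h^\sharp_t$ be the evolution of $h^\sharp:=\min(h+1,h')$. Then w.o.p., for all $t\le n^2$ and all $y$,
\[
h_t^\sharp(y)=h_t(y)\quad\Longrightarrow\quad v_t(y)\le R.
\]
\end{lemma}

\begin{proof}
Set $R_0:=\lceil(1-\theta)^{-1}\log^2n\rceil$. Let $\sigma$ be the first time at which $\min v_t>0$ or $\max v_t\le R_0$. We may assume that $\sigma>0$. Call a site $z$ \emph{descending} if $v(z-1)>v(z)$, and \emph{ascending} if $v(z-1)<v(z)$. Initially, $h^\sharp$ is a height function of $\eta+\delta^X-\delta^Y$, where $X$ is descending and $Y$ is ascending. The set $\{h^\sharp=h\}$ is the arc $[X,Y)$. As long as this description holds, the maximum of $v$ on that arc is the larger of
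\[
\alpha:=v(X)\qquad\text{and}\qquad\beta:=v(Y-1),
\]
both of which start at $0$.

\emph{Conditional dynamics.} A ring that moves both or neither of $\eta,\eta'$ does not affect $X$ or $Y$. Consider a ring at $z$ that moves only one of them, and write $\{\eta_z,\eta'_z\}=\{a,a+r\}$. Conditionally on the trajectories of $\eta$ and $\eta'$, the levels of such rings are independent, and each $j\in(a,a+r]$ has probability proportional to $g'_j$. If $X=z$, then $X$ jumps exactly when $j=a+1$. If $Y=z$, then $Y$ jumps exactly when $j=a+r$. These events have conditional probabilities
\begin{equation}\label{pq}
P\ge\frac{1-\theta}{1-\theta^r}\qquad\text{and}\qquad Q\le\frac{\theta^{r-1}(1-\theta)}{1-\theta^r},
\end{equation}
both equal to $1$ if $r=1$. Let $X$ and $Y$ follow these rules separately, up to time $\sigma$. We kill $X$ as soon as $\alpha\ge R_0$, and $Y$ as soon as $\beta\ge R_0$.

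By unimodality, an annihilation can occur only at a strict minimum or a strict maximum of $v$. One at the minimum triggers $\sigma$. One at the maximum can leave $X$ on a non-descending site, or $Y$ on a non-ascending site, only if the corresponding label is at least $R_0$. Thus, until $\sigma$ or until it is killed, $X$ stays on descending sites, and likewise $Y$ on ascending ones. They use disjoint sets of rings, so they are conditionally independent. They describe $h^\sharp_t$ as long as both are alive.

\emph{Geometric tails.} Let $F(j)$ be the conditional probability that $X$ is alive and $\alpha\ge j$. We claim that $F(j)\le\theta^j$ for all $j\ge0$, including just after a ring and before killing. Consider a discrepancy leaving a descending site $z$, with $v(z)=i$ and $v(z-1)=i+r$. Then $\{X=z\}=\{\alpha=i\}$, and $\alpha$ takes no value in $(i,i+r)$. If $X=z$, then $\alpha$ becomes $i+1$ when $X$ stays, and does not increase when $X$ jumps. So only $F(i+1)$ can increase. By \eqref{pq}, its new value is
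\[
P\,F(i+r)+(1-P)F(i)\le\theta^i\big(1-P(1-\theta^r)\big)\le\theta^{i+1}.
\]
The analogous function $\widetilde F$ for $\beta$ obeys the same bound. Indeed, when a discrepancy leaves an ascending site with $v(z-1)=i$ and $v(z)=i+r$, only the values $\widetilde F(j)$ with $i<j<i+r$ can increase. They become
\[
(1-Q)\widetilde F(i+r)+Q\,\widetilde F(i)\le\theta^{i+r}+Q\,\theta^i(1-\theta^r)\le\theta^{i+r-1}\le\theta^j.
\]
The expected number of jumps by time $n^2$ is $\cO(n^3)$. Hence a killing occurs by then with probability at most $Cn^3\theta^{R_0}$.

\emph{Repeated trials.} If $\max v_\sigma\le R_0$, this bound persists and there is nothing more to prove. Otherwise, at time $\sigma$ a discrepancy jumps from a descending site $z$ with $v(z)=0$ onto the ascending site $z+1$. By the computation above with $i=0$, the conditional probability that $X$ is alive and does not make this jump is at most $\theta$. The conditional probability that $Y$ is alive and differs from $z+1$ is $\widetilde F(1)\le\theta$. So with conditional probability at least $(1-\theta)^2$, either a killing has occurred or $X$ lands on $Y$. In the latter case, $h^\sharp=h+1$ from then on.

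If neither happens, then $h_\sigma^\sharp\ge\min(h_\sigma+1,h'')$, where $h'':=\max(h_\sigma,h'_\sigma-R_0)$. The pair $(h_\sigma,h'')$ satisfies the assumptions of the lemma, and $h'_\sigma\le h''+R_0$. Let $f_i$ be the supremum, over admissible pairs, of the probability that $h_t^\sharp(y)=h_t(y)$ and $v_t(y)>iR_0$ for some $t\le n^2$ and some $y$. Monotonicity and the strong Markov property give
\[
f_i\le Cn^3\theta^{R_0}+\big(1-(1-\theta)^2\big)f_{i-1},\qquad i\ge1.
\]
Take $i=\lceil(1-\theta)^{-2}\log^2n\rceil$. Then $f_i$ is smaller than any power of $1/n$, and $iR_0=n^{o(1)}\le R$.
\end{proof}

\subsection{Proof of the variational formula}

To apply Lemma \ref{lm:layer} under the weaker assumption \eqref{concave}, we check that high levels are never used.

\begin{lemma}[No large pile]\label{lm:pile}
If $\omega$ is $2K$-regular, then w.o.p.\ $\omega_x(t)\le3L$ for all $x$ and all $t\le n^2$.
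\end{lemma}

\begin{proof}
Let $\zeta$ be a stationary process with $3Kn$ particles. The maximum of $(\omega(t)-\zeta(t))(I)$ over arcs $I$ never increases. Indeed, the sum over an arc increases only when a positive discrepancy enters it or a negative one leaves it. Before the jump, the arc obtained by adding or removing the departure site had a sum at least as large as the new one. By Chernoff's bound and $L\gg\log n$, the initial maximum is w.o.p.\ at most $L+\max_I(2K|I|-\zeta(I))\le2L$. Moreover, $\zeta$ is stationary and jumps at rate $\cO(n)$, so it has a site with more than $L$ particles before time $n^2$ with probability at most $Cn^4e^{-cL}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:var}]
Since $\eta\le\omega$, we have $h\le h(x)+W^x$, and the first claim follows. For the second, write $\eta=\eta^-+\delta^{x_0}$ and normalize $h^{[x_0]}=h$. Fix $x\in[x_0,x_0+n)$ and set
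\[
\underline h:=h^{[x+1]}-1,\qquad h':=h(x)+W^x,\qquad h^\sharp:=\min(\underline h+1,h').
\]
We have $\underline h\le h\le h'$, with equality at $x$. In particular, $h^\sharp\le h^{[x]}$. Let $z_0\in(x-n,x]$ be the last site used by the wedge. On $(z_0,x]$ the wedge equals $\omega$, which dominates $\eta^-+\delta^{x+1}$ there, and on $(x-n,z_0)$ it is empty. Hence $h'-\underline h$ is unimodal with minimum $0$.

The configurations of $\underline h,h',h^\sharp$ all lie below $\omega+\delta^{x+1}$. By Lemma \ref{lm:pile}, w.o.p.\ their evolutions up to time $n^2$ are unchanged if we delete all clocks of level above $4L$. By \eqref{concave} and \eqref{def:L}, the truncated rates satisfy the hypothesis of Lemma \ref{lm:layer}. Its conclusion therefore holds w.o.p.\ for the pair $(\underline h,h')$, simultaneously for the $n$ choices of $x$.

If $\gamma_t(y)=x$, then \eqref{source} gives $h_t^{[x]}(y)=h_t(y)=\underline h_t(y)$. Thus $h_t^\sharp(y)=\underline h_t(y)$, and so $h'_t(y)\le h_t(y)+R$.
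\end{proof}

\section{Elimination of the last discrepancies}\label{sec:coalescence}

Fix a time $T\le n^2$. Let $V^x$ be the wedges of the configuration with $K$ particles on each site, and define the \emph{cost}
\[
G(x,y):=V_T^x(y).
\]
It depends only on the clocks, and its law is invariant under rotations. Let $\eta\in\Omega$ be $K$-regular, with height function $h$, and let $\eta^-\le\eta$ have $m-1$ particles. Then $h\le h(x)+V^x+L$, and $V^x$ lies below the wedge $W^x$ of the $2K$-regular configuration $\eta+K$. By Proposition \ref{pr:var}, w.o.p., for all $y$ and with $\gamma=\gamma_T(y)$,
\begin{equation}\label{hopflax}
h_T(y)-R\ \le\ \min_x\{h(x)+G(x,y)\}\ \le\ h(\gamma)+G(\gamma,y)\ \le\ h_T(y)+R.
\end{equation}

\subsection{Local decoupling of the cost}

For an arc $B=(y,y']$, let $N_B(x):=G(x,y)-G(x,y')$. This is the number of particles in $B$ at time $T$ when starting from $V^x$. For $I\subseteq\dZ_n$, set
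\[
D(I):=\max_{B}\ \max_{x,x'\in I}|N_B(x)-N_B(x')|.
\]
It measures how far $G$ is, on $I\times\dZ$, from being a function of $x$ plus a function of $y$. We will show that $D(I)$ is small for most short arcs. The reason is that planarity prevents $N_B$ from oscillating repeatedly.

\begin{lemma}[No alternation]\label{lm:planar}
W.o.p., there are no arc $B$, integer $a$ and points $x_1<x_2<x_3<x_4<x_1+n$ such that
\[
N_B(x_1),\,N_B(x_3)<a-R\qquad\text{and}\qquad N_B(x_2),\,N_B(x_4)>a+R.
\]
\end{lemma}

\begin{proof}
Let $H,H'$ be two of the wedges $V^x$, each shifted by an integer constant, and let $h=\min(H,H')$. There are polynomially many such configurations, and each has at most $K$ particles per site. So w.o.p.\ they all satisfy \eqref{hopflax}. If, say, $h(\gamma)=H(\gamma)$, then $H\le h(\gamma)+V^\gamma$, and hence $H_T(y)\le h_T(y)+R$. Therefore,
\begin{equation}\label{softmin}
h_T\ge\min(H_T,H'_T)-R.
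\end{equation}

Suppose that an alternation occurs for $B=(y,y']$. Let $H^i$ be the shift of $V^{x_i}$ such that $H^i_T(y)=a$ if $i$ is odd, and $H_T^i(y')=0$ if $i$ is even. Then $H^i_T(y')>R$ for odd $i$, and $H^i_T(y)>a+R$ for even $i$. Let $h^{\rm o}_t$ and $h^{\rm e}_t$ be the evolutions of $\min(H^1,H^3)$ and $\min(H^2,H^4)$. Define
\[
U^i_t:=\{H_t^i<h_t^{\rm e}\}\quad(i\text{ odd}),\qquad U^i_t:=\{H_t^i<h_t^{\rm o}\}\quad(i\text{ even}).
\]
Sets of opposite parity are disjoint, since $h^{\rm o}_t<h^{\rm e}_t$ on the former and $h^{\rm e}_t<h^{\rm o}_t$ on the latter. By \eqref{softmin}, we have $y\in U^1_T\cap U^3_T$ and $y'\in U^2_T\cap U^4_T$. By \eqref{maxprinciple}, a point can join $U^i$ only if one of its neighbours is already in it. Tracing back, we find nearest-neighbour paths $z^i_t\in U^i_t$, $t\le T$, ending at $y$ for odd $i$ and at $y'$ for even $i$.

At time $0$, the difference defining $U^i_0$ is unimodal and minimal at $x_i$, because no site holds more than $K$ particles. So $U_0^i$ is an arc containing $x_i$. We can thus lift the paths to $\dZ$ so that
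\[
z^1_t<z^2_t<z^3_t<z^4_t<z^1_t+n
\]
at $t=0$. Consecutive paths never meet. They cannot swap either, since a ring changes heights at a single point of the cycle. So these inequalities hold at time $T$, contradicting $z^1_T\equiv z_T^3\pmod n$.
\end{proof}

Let $\kappa_z:=\osc N_{\{z\}}$, so that $\osc N_B\le\kappa(B)$. For $r\le n$, let $\cE_r$ be the event that the conclusion of Lemma \ref{lm:planar} holds, that $\max_z\kappa_z\le R$, and that $\sum_z\kappa_z\le r$.

\begin{lemma}[Decoupling]\label{lm:flat}
For every non-empty arc $I$ and every $s\ge R\log^2n$,
\[
\PP\big(\cE_r\cap\{D(I)>s\}\big)\le C\,\frac{|I|}n\Big(\frac rs\Big)^{5/4}.
\]
\end{lemma}

\begin{proof}
Work on $\cE_r$. As $D\le r$, we may assume that $s\le r$. The event $\cE_r$ is invariant under rotations, and $I$ has at least $n/(2|I|)$ disjoint translates. It thus suffices to show that any family of disjoint arcs has at most $C(r/s)^{5/4}$ members with $D>s$.

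Cut $\{1,\ldots,n\}$ into at most $Cr/s$ consecutive cells of $\kappa$-mass at most $s/4$. Group the cells into dyadic blocks, which form $q\le C\log(2r/s)$ generations. Every interval of $\{1,\ldots,n\}$ is a union of at most $2q$ blocks and two pieces of cells. Every arc is such an interval or the complement of one. So $D(I)>s$ implies that, for some block $B$, the function $N_B$ oscillates by at least $s':=s/(4q)\ge10R$ on $I$.

In that case $\kappa(B)\ge s'$, and there is a multiple $a$ of $\lfloor s'/3\rfloor$ such that $N_B$ takes on $I$ a value below $a-R$ and a value above $a+R$. Given $B$, there are at most $C\kappa(B)/s'$ possible values of $a$. Given $B$ and $a$, at most three disjoint arcs qualify, by Lemma \ref{lm:planar}. The number of arcs with $D>s$ is therefore at most
\[
C\sum_{B\text{ block}}\frac{\kappa(B)}{s'}\le C\,\frac{q^2r}s\le C\Big(\frac rs\Big)^{5/4}.\qedhere
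\]
\end{proof}

\subsection{Absence of near-ties}

We next show that equilibrium fluctuations separate competing starting points, whatever the cost may be.

\begin{lemma}[Near-ties]\label{lm:ties}
Let $h$ be a height function of $\eta\sim\pi$. Let $f\colon\dZ\to\mathbb R$ be deterministic with $f(x+n)=f(x)+m$, and view $\Phi=h+f$ as a function on $\dZ_n$. Let $n^{2/5}\le\ell\le n$ and $s,M\ge1$. The probability that $\{\Phi\le\min\Phi+s\}$ contains two points at distance more than $\ell/2$ is at most
\[
C\Big(\frac{Ms}{\sqrt\ell}+\frac n{\ell M^{24}}\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $Ms\le c\sqrt\ell$ for a small constant $c$. Put $b=\lfloor\ell/20\rfloor$. Cover the cycle, with bounded overlap, by $\cO(n/\ell)$ arcs of the form $I=[x,x+b]$. To each of them attach the larger arc $I^+=(x-b,x+2b)$ and the two \emph{buffers} $(x-b,x]$ and $(x+b,x+2b]$. Call a buffer \emph{typical} if its number of particles is within $M\sqrt b$ of $bm/n$. By Markov's inequality for the $24$th moment, all buffers are typical except with probability $Cn/(\ell M^{24})$.

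Set $\Delta_I:=\min_I\Phi-\min_{\dZ_n\setminus I^+}\Phi$. On the event of the lemma, $|\Delta_I|\le s$ for some $I$. Fix $I$ and condition on all sites outside its buffers. This determines the total number $S$ of particles in the buffers. If $j$ of them are in the left one, then $\Delta_I=j_\star-j$, where $j_\star$ is determined by the conditioning. By \eqref{llt}, as long as $j/b$ and $(S-j)/b$ stay in a compact subset of $(0,\infty)$, the conditional law of $j$ is, up to bounded factors, proportional to
\[
\exp\Big\{b\,\Lambda\Big(\frac jb\Big)+b\,\Lambda\Big(\frac{S-j}b\Big)\Big\},\qquad\Lambda(\lambda):=\log Z(\lambda)-\lambda\log\phi(\lambda).
\]
The function $\Lambda$ is smooth. So if $j$ makes both buffers typical, then each of the values $j+i$, $0\le i\le\sqrt b/M$, is at least a constant times as likely as $j$. If also $|j-j_\star|\le s$, then at least $\sqrt b/(2M)$ of these values exceed $j_\star$. There are at most $2s+1$ such $j$, whence
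\[
\PP\big(|\Delta_I|\le s,\text{ both buffers typical}\big)\le C\,\frac{Ms}{\sqrt\ell}\ \PP(\Delta_I<0).
\]
When $\Delta_I<0$, the arc $I^+$ contains all minimizers of $\Phi$. Hence $\sum_I\PP(\Delta_I<0)\le C$, and summing over $I$ concludes the proof.
\end{proof}

\subsection{Proof of the contraction}

\paragraph{Choice of parameters.}
Call \emph{scale} any number $\ell=2^{-i}n\ge n^{2/5}$ with $i\ge1$, and set
\[
s_\ell:=\beta\sqrt n\,(\ell/n)^{2/3}\ \ge\ \beta n^{1/10}.
\]
Apply Lemma \ref{lm:ties} with $s=s_\ell$ and $M=\beta^{-1/2}(n/\ell)^{1/12}$. The resulting bounds sum over all scales to at most $C\sqrt\beta$. We fix $\beta\in(0,1)$ so that this is at most $10^{-4}$.

Next, apply Lemma \ref{lm:flat} with $r=2\delta\sqrt n$, $s=s_\ell/100$ and $|I|\le5\ell$. The resulting bound is $C(\delta/\beta)^{5/4}(\ell/n)^{1/6}$. We fix $\delta$ so that its sum over all scales is at most $0.01$. By Proposition \ref{pr:sandwich} and Lemmas \ref{lm:pile} and \ref{lm:planar}, there is $t_0=Cn^{3/2}$ such that $\PP(\cE_r)\ge0.99$ for every $T\in[t_0,2t_0]$.

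Finally, consider under $\pi$ the martingale $J_s+F_{t-s}(\eta(s))$, $s\le t$, whose terminal value is $J_t$. By \eqref{def:w}, a jump from $x$ changes it by $w_{t-s}(\eta-\delta^x,x)$. Proposition \ref{pr:current} and \eqref{palm} thus give
\[
\bar g_m\int_0^t\EE_{m-1}\Big[\sum_xw_s(\eta^-,x)^2\Big]ds\le\Var(J_t)\le\frac{Ct}{\sqrt n}.
\]
Taking $t=2t_0$, we fix $T\in[t_0,2t_0]$ such that $\EE_{m-1}[\sum_xw_T(\eta^-,x)^2]\le C/\sqrt n$.

\paragraph{The good set.}
Let $y_0$ be uniform on $\dZ_n$ and independent of everything else. For $\eta\in\Omega$ with height function $h$, and for $a\ge0$, put
\[
\Phi_y(x):=h(x)+G(x,y)-\min_{x'}\{h(x')+G(x',y)\},\qquad S_a:=\bigcup_y\{x\in\dZ_n\colon\Phi_y(x)\le a\}.
\]
Say that there is a \emph{tie} if, for some scale $\ell$, the set $\{\Phi_{y_0}\le s_\ell\}$ contains two points at distance more than $\ell/2$. Let $\Omega_\star$ be the set of $K$-regular $\eta\in\Omega$ such that a tie has probability at most $0.1$, and such that $\sum_xw_T(\eta^-,x)^2\le n^{-9/20}$ for some $\eta^-\le\eta$ in $\Omega_{m-1}$.

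Since $G$ is independent of the initial state, a tie has probability at most $10^{-4}$ when $\eta\sim\pi$. Markov's inequality, applied with $(\eta^-,\eta)=(\zeta^{m-1}(0),\zeta^m(0))$, now shows that $\pi(\Omega_\star)\ge0.99$.

\begin{lemma}[Dichotomy]\label{lm:dichotomy}
Let $\eta\in\Omega_\star$, and let $U=[X,Y)$ be a deterministic arc. With probability at least $0.8$, the following holds for every $a\ge2R$: if $S_a$ meets both $U$ and its complement, then
\[
a\ge\tfrac\beta3\,n^{1/10}\qquad\text{and}\qquad D(S_a)\le a/10.
\]
\end{lemma}

\begin{proof}
Let $\gamma_0=\gamma_T(y_0)$ be the source over the configuration $\eta^-$ from the definition of $\Omega_\star$. Its law is $w_T(\eta^-,\cdot)$. By the Cauchy--Schwarz inequality, it lies within $n^{2/5}$ of $X$ or $Y$ with probability at most $C(n^{2/5}n^{-9/20})^{1/2}=o(1)$. By \eqref{hopflax} and our choice of parameters, with probability at least $0.8$:
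\begin{enumerate}[(i)]
\item $\Phi_{y_0}(\gamma_0)\le2R$, and $\gamma_0$ is at distance more than $n^{2/5}$ from $X$ and $Y$;
\item there is no tie;
\item $D([Z-2\ell,Z+2\ell])\le s_\ell/100$ for $Z\in\{X,Y\}$ and every scale $\ell$.
\end{enumerate}
Suppose that $S_a$ meets $U$ and its complement. Then some point of $S_a$ is on the other side from $\gamma_0$, and a shortest arc joining the two contains $X$ or $Y$, say $X$. Let $z$ be a point of $S_a$ farthest from $\gamma_0$. Their distance is at least that from $\gamma_0$ to $X$, so by (i) it belongs to $(\ell/2,\ell]$ for some scale $\ell$. Thus $S_a\subseteq[X-2\ell,X+2\ell]$, and (iii) gives $D(S_a)\le s_\ell/100$.

Choose $y$ with $\Phi_y(z)\le a$. By (i) and (ii), we have $\Phi_{y_0}(z)>s_\ell$. Since $\gamma_0\in S_a$,
\[
s_\ell<\Phi_{y_0}(z)\le\Phi_{y_0}(\gamma_0)+\Phi_y(z)-\Phi_y(\gamma_0)+D(S_a)\le2a+\frac{s_\ell}{100}.
\]
So $s_\ell\le3a$, which implies both conclusions.
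\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:contraction}]
Let $h$ and $h+u$ be height functions of $\eta$ and $\xi$, with $\min u=0$ and $\max u=a$.

\emph{Case 1: $u$ is unimodal and $a>n^{1/20}$.} By \eqref{hopflax} for $\eta$ and for $\xi$, w.o.p.\ $u_T(y)$ is within $2R$ of
\[
\widetilde u(y):=\min_x\{h(x)+u(x)+G(x,y)\}-\min_x\{h(x)+G(x,y)\}
\]
for all $y$. Both minima are attained in $S_a$. Apply Lemma \ref{lm:dichotomy} to the arc $U=\{u>a/2\}$. If $S_a$ is contained in $U$ or in its complement, then $u$ oscillates by at most $a/2$ on $S_a$, so $\osc\widetilde u\le a/2$. Otherwise $D(S_a)\le a/10$. Replacing $y$ by $y'$ changes both minima by amounts lying between the extreme values of $G(\cdot,y')-G(\cdot,y)$ on $S_a$, so then $\osc\widetilde u\le a/10$. Hence $\osc u_T\le a/2+4R$ with probability at least $0.8-o(1)$. Since $d(\eta(T),\xi(T))=\osc u_T\le a=d(\eta,\xi)$, the claim follows.

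\emph{Case 2: $a\le n^{1/20}$.} Write $u$ as the sum of the indicators of the connected components of the sets $\{u\ge j\}$, $j\ge1$. There are $d(\eta,\xi)$ such arcs. Adding them to $h$ one at a time gives a path of height functions between $h$ and $h+a$. Their configurations lie between $\eta\wedge\xi$ and $\eta\vee\xi$, so they are $K$-regular.

Consider one step of this path, corresponding to an arc $U=[X,Y)$. Its two configurations have the form $\xi^-+\delta^X$ and $\xi^-+\delta^Y$. By \eqref{source}, their height difference at $(T,y)$ is $\one_{(\gamma_T(y)\in U)}$, where sources are taken over $\xi^-$. By \eqref{hopflax} for $\xi^-+\delta^X$, w.o.p.\ all these sources lie in $S_{a+2R}$. As $a+2R<\frac\beta3n^{1/10}$, Lemma \ref{lm:dichotomy} shows that with probability at least $0.8-o(1)$ they all lie in $U$ or all lie outside it. The height difference is then constant, so the two configurations coincide at time $T$. In any case their distance is at most $1$. Summing over the steps proves the claim.
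\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
The lower bound is Theorem \ref{th:general}(i). For the upper bound, fix any $\xi\in\Omega$, and set $\eta:=\zeta^m$ and $\omega:=\zeta^{m+\lfloor\sqrt n\rfloor}$. By Proposition \ref{pr:sandwich}, after a time $\cO(n^{3/2})$ we have $\xi\le\omega$ with probability at least $0.99$. We take this instant as the new origin of time.

Let $N:=\lceil20\log n\rceil$. Call an index $i$ \emph{good} if $\eta(iT)\in\Omega_\star$ and $\omega(iT)$ is $K$-regular. By stationarity, each index is good with probability at least $0.99-o(1)$. By Markov's inequality, with probability at least $0.96-o(1)$, each of the ranges $[0,N)$ and $[N,2N)$ contains at least $N/2$ good indices.

Consider a process $\xi'\le\omega$ with $m$ particles, whose height difference with $\eta$ is unimodal or has oscillation at most $n^{1/20}$. These properties persist in time, and $d(\eta,\xi')$ never increases. By Proposition \ref{pr:contraction},
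\[
d\big(\eta(jT),\xi'(jT)\big)\,\Big(\frac43\Big)^{\#\{i<j\colon i\text{ is good}\}}
\]
is a supermartingale. So the probability that $N$ consecutive steps include $N/2$ good ones and still leave $\xi'\ne\eta$ is at most $m(3/4)^{N/2}=o(1/n)$.

We first apply this to the $n$ wedges $W^x$ of $\omega(0)$. Their height differences with $\eta$ are unimodal, because $\eta\le\omega$. Thus, on the above events and up to probability $o(1)$, they all coincide with $\eta$ at time $NT$. Each $W^x_{NT}$ is then a height function of $\eta(NT)$, and so is any minimum of integer shifts of them. Proposition \ref{pr:var}, applied to $\xi(0)\le\omega(0)$, shows that w.o.p.\ the height difference between $\xi(NT)$ and $\eta(NT)$ then has oscillation at most $R\le n^{1/20}$.

We now apply the supermartingale bound to $\xi$ itself, during the next $N$ steps. Altogether,
\[
\PP\big(\xi(2NT)\neq\eta(2NT)\big)\le0.05+o(1),
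\]
uniformly in the initial state. Since $\eta$ is stationary, $\tmix(1/4)=\cO(n^{3/2}\log n)$. The bound for general $\varepsilon$ follows from $\tmix(\varepsilon)\le\lceil\log_2(1/\varepsilon)\rceil\,\tmix(1/4)$; see \cite{LP}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACH} A. Aggarwal, I. Corwin and M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. Preprint, 2024.

\bibitem{ACS} A. Aggarwal, I. Corwin and D. Schmid. Periodic directed landscape. arXiv:2607.18104.

\bibitem{BL} J. Baik and Z. Liu. Fluctuations of TASEP on a ring in relaxation time scale. \emph{Comm. Pure Appl. Math.}, 71, 2018.

\bibitem{BKS} M. Bal\'azs, J. Komj\'athy and T. Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 48(1):151--187, 2012.

\bibitem{BS07} M. Bal\'azs and T. Sepp\"al\"ainen. Exact connections between current fluctuations and the second class particle in a class of deposition models. \emph{J. Stat. Phys.}, 127, 2007.

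\bibitem{BS10} M. Bal\'azs and T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.}, 171, 2010.

\bibitem{BD} R. Bubley and M. Dyer. Path coupling: a technique for proving rapid mixing in Markov chains. In \emph{Proc. 38th FOCS}, 1997.

\bibitem{CP} E. Cator and L. P. R. Pimentel. On the local fluctuations of last-passage percolation models. \emph{Stochastic Process. Appl.}, 125, 2015.

\bibitem{DEM} B. Derrida, M. R. Evans and D. Mukamel. Exact diffusion constant for one-dimensional asymmetric exclusion models. \emph{J. Phys. A}, 26, 1993.

\bibitem{Fill} J. A. Fill. Eigenvalue bounds on convergence to stationarity for nonreversible Markov chains, with an application to the exclusion process. \emph{Ann. Appl. Probab.}, 1, 1991.

\bibitem{GS} L.-H. Gwa and H. Spohn. Six-vertex model, roughened surfaces, and an asymmetric spin Hamiltonian. \emph{Phys. Rev. Lett.}, 68, 1992.

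\bibitem{Hajek} J. H\'ajek. Some extensions of the Wald--Wolfowitz--Noether theorem. \emph{Ann. Math. Statist.}, 32, 1961.

\bibitem{HKS} J. Hermon, G. Kozma and J. Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187.

\bibitem{HS} J. Hermon and J. Salez. Cutoff for the mean-field zero-range process with bounded monotone rates. arXiv:1811.03520.

\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling limits of interacting particle systems}. Springer, 1999.

\bibitem{Lacoin} H. Lacoin. The cutoff profile for the simple exclusion process on the circle. \emph{Ann. Probab.}, 44(5):3399--3430, 2016.

\bibitem{Lax} P. D. Lax. Hyperbolic systems of conservation laws II. \emph{Comm. Pure Appl. Math.}, 10, 1957.

\bibitem{LP} D. A. Levin and Y. Peres. \emph{Markov chains and mixing times}. Second edition, American Mathematical Society, 2017.

\bibitem{Liggett} T. M. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.}, 4, 1976.

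\bibitem{MS} M. Merle and J. Salez. Cutoff for the mean-field zero-range process. arXiv:1804.04608.

\bibitem{SS} D. Schmid and A. Sly. Mixing times for the TASEP on the circle. arXiv:2203.11896.

\bibitem{Sep} T. Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.}, 27, 1999.

\bibitem{Spitzer} F. Spitzer. Interaction of Markov processes. \emph{Advances in Math.}, 5:246--290, 1970.

\bibitem{Tran} H.-Q. Tran. The mean-field zero-range process with unbounded monotone rates: mixing time, cutoff, and Poincar\'e constant. arXiv:2104.10478.

\end{thebibliography}
\end{document}
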